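# Kosterlitz-Thouless phases of dipolar bosons with density-induced tunneling: a proof at large filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of the extended Bose-Hubbard model with density-induced tunneling show a staggered and an ordinary superfluid separated by a normal fluid. We prove this phase diagram in the thermodynamic limit, at large filling $\nu$ and weak correlated hopping, for every nearest-neighbor repulsion $V<U/4$. Correlations decay algebraically in both superfluids and exponentially between them. Both boundaries obey the asymptotically exact law $T_{\rm KT}=2\nu|t+2\nu t'|/K_c$, where $K_c$ is the critical coupling of the classical XY model. The upper bounds hold despite the sign problem. The lower bounds need no occupation cutoff when $tt'\ge0$, and one distant cutoff otherwise. Special cases are a Kosterlitz-Thouless phase in the standard two-dimensional Bose-Hubbard model and condensation at positive temperature in three dimensions.

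## I. Introduction

Dipolar atoms in an optical lattice tunnel with an amplitude that depends on the local density. When this density-induced tunneling (DIT) opposes the single-particle hopping and exceeds it, coherence moves to the corner of the Brillouin zone. The resulting staggered superfluid was found numerically in the ground state [1–3].

Suthar and Ng [4] studied it at finite temperature with Gutzwiller theory and quantum Monte Carlo, near two particles per site. They found a normal fluid between the staggered and ordinary superfluids, with phase boundaries of opposite slope. A finite-size analysis at one parameter point indicated a Kosterlitz-Thouless (KT) transition.

Much less has been proved. A KT phase, meaning algebraic decay of correlations, is established for the classical XY model [5,6] and survives dilution [7,8]. For quantum lattice models there are algebraic upper bounds [9], and bosonic correlations decay exponentially at high temperature [10]. Condensation is known for hard-core lattice bosons at half filling, by reflection positivity [11,12], and a recent preprint treats the dilute hard-sphere gas in three dimensions [13]. We know of no proof of a KT phase in a Bose-Hubbard model, with or without DIT.

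Here we give such a proof and locate the transitions:

$$T_{\rm KT}=\frac{2\nu\,|t+2\nu t'|}{K_c}\,[1+o(1)]. \tag{1}$$

Numerically, $K_c\simeq1.1199$ [14]. Equation (1) is what the familiar substitution $b_i\to\sqrt\nu\,e^{i\theta_i}$ suggests [15]. The difficulty is to justify it at all distances in a gapless phase. We do this by bounding the quantum correlations above and below by classical ones, uniformly in the system size.

Section II defines the model and develops the tools. Section III states the results and their limits. Sections IV and V prove the lower and upper comparisons, Sec. VI derives the decay laws, and Sec. VII concludes.

## II. Hamiltonian and methods

### A. Extended Bose-Hubbard model with DIT

We work on the torus $(\mathbb Z/L\mathbb Z)^d$, with $d\ge2$, even $L\ge4$ and graph distance $|x-y|$. The Hamiltonian is

$$H=-\sum_{\langle i,j\rangle}\Big[b_i^\dagger\big(t+t'(n_i+n_j)\big)b_j+{\rm H.c.}\Big]+\frac U2\sum_i n_i(n_i-1)+V\sum_{\langle i,j\rangle}n_in_j-\mu\sum_i n_i .$$

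Here $U>0$ and $v=V/U$ satisfies $0\le 2dv<1$. Occupations range over the integers in $I=[n_-,n_+]$. The untruncated model has $n_-=0$ and $n_+=\infty$. Define

$$\nu=\frac{\mu+U/2}{U+2dV},\qquad \sigma={\rm sgn}(t+2\nu t'),\qquad K=\frac{2\nu|t+2\nu t'|}{T},$$

with $\sigma=1$ if $K=0$. The filling $\nu$ minimizes the diagonal energy. We assume $\ell=\min(\nu-n_-,n_+-\nu)>0$, so that $\ell=\nu$ without truncation. Our small parameter is

$$\delta=\max\Big\{\sqrt{U/T},\ \frac{\sqrt{T/U}}{\ell},\ \frac{\nu|t'|}{\sqrt{UT}}\Big\}. \tag{2}$$

A hop from $j$ to $i$ has matrix element $-[t+t'(n_i+n_j-1)]\sqrt{(n_i+1)n_j}$. For the lower bounds only, we require these elements to have one sign:

$$\sigma(t+t'k)\ge0\quad\text{for all integers } 2n_-\le k\le 2n_+-2. \tag{S}$$

The observables are

$$G(x,y)=\sigma^{|x-y|}\langle b_x^\dagger b_y\rangle,\qquad M(\mathbf k)=\sum_y e^{i\mathbf k\cdot y}\langle b_0^\dagger b_y\rangle,\qquad \rho_s=-T\,\frac{\mathcal Z''(0)}{\mathcal Z(0)}.$$

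Here $\mathcal Z(\alpha)$ is the partition function with Peierls phase $\alpha_e=\alpha/L$ on bonds along the first axis and $\alpha_e=0$ on the others. In $d=2$, $\rho_s$ is the winding-number stiffness used in [4]. We write $\mathbf k_\sigma=0$ for $\sigma=1$ and $\mathbf k_\sigma=(\pi,\dots,\pi)$ for $\sigma=-1$.

Throughout, $K\le K_{\max}$ for an arbitrary fixed $K_{\max}$. Constants may depend on $d$, $v$ and $K_{\max}$. "Small $\delta$" means below a threshold that depends on the constants already chosen, but never on $L$ or $I$.

### B. Classical XY model

Orient each bond $e=(i,j)$ along a positive axis and put $\nabla_e\theta=\theta_j-\theta_i$. For couplings $K_e\ge0$ and integer charges $k=(k_i)$, let

$$Z(k,\alpha)=\int d\theta\,\exp\Big[ik\cdot\theta+\sum_eK_e\cos(\nabla_e\theta+\alpha_e)\Big],$$

where $d\theta$ is normalized. Let $k_{xy}$ be the charge $+1$ at $x$ and $-1$ at $y$. Define

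$$\Gamma(x,y)=\frac{Z(k_{xy},0)}{Z(0,0)},\qquad \Psi(\alpha)=1-\frac{Z(0,\alpha)}{Z(0,0)},\qquad \Upsilon=\Psi''(0).$$

A subscript indicates the couplings. Since $Z(0,\alpha)$ has nonnegative Fourier coefficients, $\Psi(\alpha)\le\alpha^2\Upsilon/2$. We use four published results.

- **(F1)** [6] On $\mathbb Z^2$ there is $K_c\in(0,\infty)$ such that the free infinite-volume correlation decays exponentially for $K<K_c$ and is at least $1/(8|x-y|)$ for $K\ge K_c$. For $K\ge K_c$, the correlations between the center and the boundary sites of any free square box sum to at least 1.
- **(F2)** [16] For any couplings $K_e\ge0$ and any box $\Lambda$ containing $x$ but not $y$, $\Gamma(x,y)\le\sum_{x'\in\partial\Lambda}\Gamma^\Lambda(x,x')\Gamma(x',y)$. Here $\partial\Lambda$ is the inner boundary and $\Gamma^\Lambda$ uses only the bonds in $\Lambda$.
- **(F3)** [17] For any real function $\gamma$ on the sites, $\Gamma(x,y)\le\exp[\gamma_y-\gamma_x+\sum_eK_e(\cosh\nabla_e\gamma-1)]$.
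- **(F4)** [18] For $d\ge3$, $\liminf_L L^{-d}\sum_y\Gamma_K(0,y)\ge1-K_d/K$, where $K_d=\int\frac{d^dp}{(2\pi)^d}[\sum_a(1-\cos p_a)]^{-1}$.

In the next lemma, (i) and the monotonicity of $\Gamma$ are due to Ginibre [19], and (ii) is the inequality of Messager, Miracle-Solé and Pfister [20]. The dilution bound for $\Gamma$ is due to Pei [8]. Part (iv) uses the standard Ising embedding [21].

**Lemma 1.**

(i) $Z(k+k_{xy},0)+Z(k-k_{xy},0)\ge2Z(k,0)\Gamma(x,y)$.

(ii) $|Z(k,\alpha)|\le Z(k,0)[1-\Psi(\alpha)]$.

(iii) $\Gamma$ and $\Psi$ are nondecreasing in each $K_e$. If bonds of strength $K$ are deleted independently with probability $p'$, the averages of $\Gamma$ and $\Psi$ are at least $\Gamma_{K'}$ and $\Psi_{K'}$, where $1-e^{-2K'}=(1-p')(1-e^{-2K})$.

(iv) $\partial\Gamma/\partial K_e\le(1+1/K_e)\Gamma$, and $|\langle\sin\nabla_e\theta\,\sin\nabla_{e'}\theta\rangle|\le\frac12\sum_{i\in e,\,i'\in e'}\Gamma(i,i')$.

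*Proof.* Take a twisted copy $\theta=\phi+\phi'$ and an untwisted copy $\theta'=\phi-\phi'$. This substitution preserves the uniform measure. With $\psi=\nabla\phi+\alpha/2$ and $\psi'=\nabla\phi'+\alpha/2$, the product of the two weights is $\exp(2\sum_eK_e\cos\psi_e\cos\psi_e')$.

Let $[f,g]$ be the integral of $f(\phi)g(\phi')$ against this kernel. Expanding the exponential shows that $|[f,f]|\le[f,\bar f]$. It also shows that $[f,\bar f]$ is a power series in the $K_e$ with nonnegative coefficients. The choice $f=e^{ik\cdot\phi}$ gives (ii). With $Z=Z(0,0)$ we also have

$$Z^2\,{\rm Cov}(\cos k\!\cdot\!\theta,\cos k'\!\cdot\!\theta)=2[f,f]_{\alpha=0},\qquad f=\sin(k\!\cdot\!\phi)\sin(k'\!\cdot\!\phi),$$

$$Z^2\,\partial\Psi/\partial K_e=2[\sin\psi_e,\sin\psi_e].$$

These identities give (i) and monotonicity.

They also show that $Z^2\,\partial\Gamma/\partial K_e$ and $Z^2\,\partial\Psi/\partial K_e$ are nondecreasing in $K_e$. So is $e^{K_e}/Z$. Hence $\Gamma$ and $\Psi$ are convex in $1-e^{-2K_e}$. Jensen's inequality, applied bond by bond, completes (iii).

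For (iv), put $c_i=\cos\theta_i$, so that $\Gamma(x,y)=2\langle c_xc_y\rangle$. Given all $\sin\theta_i$, the signs $\epsilon_i$ of the $c_i$ form an Ising ferromagnet with couplings $K_e|c_ic_j|$. The Griffiths inequalities give

$$\langle\epsilon_x\epsilon_y\epsilon_i\epsilon_j\rangle\le\frac{\langle\epsilon_x\epsilon_y\rangle}{\langle\epsilon_i\epsilon_j\rangle}\le\coth(K_e|c_ic_j|)\,\langle\epsilon_x\epsilon_y\rangle .$$

Using $\coth a\le1+1/a$ and $|c_ic_j|+|\sin\theta_i\sin\theta_j|\le1$, we get $\partial(Z\Gamma)/\partial K_e\le(1+1/K_e)Z\Gamma$. The first claim follows because $\partial Z/\partial K_e\ge0$.

For the second claim, expand the product into four terms. Each is $\pm c_ic_{i'}$ times two sines, and the conditional mean of $c_ic_{i'}$ is nonnegative. ∎

### C. World lines

Assume $K>0$ and apply the gauge change $b_i\to\sigma^{|i|}b_i$. Put $\kappa=\sqrt{U/T}$ and $u_i=\kappa(n_i-\nu)$. Up to a constant, the diagonal part of $H/T$ is

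$$\Phi(u)=\sum_eh_e(u),\qquad h_e(u)=\frac{u_i^2+u_j^2}{4d}+vu_iu_j .$$

With $c_0=(1-2dv)/(4d)>0$, we have $c_0(u_i^2+u_j^2)\le h_e\le(|u_i|+|u_j|)^2/4$.

A hopping element of $-H/T$ equals $Ka/2$, where

$$a=\frac{\sqrt{(n_i+1)n_j}}{\nu}\cdot\frac{t+t'(n_i+n_j-1)}{t+2\nu t'} .$$

We set $a=1$ if $n_i$ or $n_j$ lies outside $I$ before or after the hop. By (2), the first factor differs from 1 by at most $\delta(1+|u_i|+|u_j|)$, and the second by at most $2/K$ times that amount. Thus

$$K|a-1|\le C\delta\,(1+u_i^2+u_j^2). \tag{3}$$

A *history* consists of integers $n_i(0)$ and a finite set of hop times in $[-\frac12,\frac12]$ for each directed bond. These determine $n_i(\tau)$. We use the following notation:

- $N_e^\pm$ counts the hops along and against $e$, and $J_e=N_e^+-N_e^-$.
- $N_i$ counts the hops into or out of $i$.
- $q_i=n_i(\frac12)-n_i(-\frac12)$, so that $q\cdot\theta=J\cdot\nabla\theta$.
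- $\bar e$ is the set of the $4d-1$ bonds that share a site with $e$, and $\bar X=\bigcup_{e\in X}\bar e$.

In the Dyson expansion, the hop times are independent Poisson processes of rate $K/2$. Up to a constant, a history has weight $e^{-\int\Phi\,d\tau}\prod_{\rm hops}a$ if it stays in $I$, and zero otherwise.

Let $R=\delta^{-1/4}$. Let $m_i$ be the point of $[-R,R]$ nearest to $u_i(0)$, and put $s_i=u_i(0)-m_i$. Since $\Phi$ is quadratic,

$$\Phi(u(\tau))=\Phi(m)+\Phi'(m)\cdot s+\Phi'(m)\cdot[u(\tau)-u(0)]+\Phi(u(\tau)-m).$$

Fix $m$, which takes finitely many values. If $|m_i|<R$, then $s_i=0$. Otherwise $s_i$ runs over a half-line of spacing $\kappa$ and has the sign of $m_i$. In that case $\partial_i\Phi(m)$ has the same sign and modulus at least $(1-2dv)R$.

The weight $e^{-\Phi'(m)\cdot s}$ therefore normalizes to a product law. Under it, $|s_i|$ is stochastically bounded by $\kappa$ plus an exponential variable of rate $(1-2dv)R$. Let $\mathbb E_m$ average over this law and the Poisson processes.

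The remaining weight is $\prod_ew_e$, where $w_e=A_eD_ee^{Y_e}$ and

$$A_e=\prod_{\text{hops on }e}a,\qquad Y_e=-\int h_e'(m)\cdot[u(\tau)-u(0)]\,d\tau,$$

$$D_e=\mathbf 1[n_i(\tau),n_j(\tau)\in I\ \text{for all }\tau]\;e^{-\int h_e(u(\tau)-m)\,d\tau}.$$

With positive constants $\pi(m)$, we obtain

$$\mathcal Z(\alpha)=\sum_m\pi(m)\,\mathbb E_m\Big[\mathbf 1(q=0)\,e^{iJ\cdot\alpha}\prod_ew_e\Big], \tag{4}$$

$$\mathcal Z(0)\,G(x,y)=\frac\nu2\sum_\pm\sum_m\pi(m)\,\mathbb E_m\Big[\mathbf 1(q=\pm k_{xy})\,o_xo_y\prod_ew_e\Big]. \tag{5}$$

Here $o_x=[\max\{n_x(\frac12),n_x(-\frac12),0\}/\nu]^{1/2}$. Lemma 2 below shows that these expressions converge absolutely.

*Reversal* sends $\tau\to-\tau$ and reverses every hop. It preserves $\mathbb E_m$, $w_e$ and $o_x$, because $H$ is real and symmetric. It changes the sign of $J$.

Fix an integer $Q\ge4$ and define

$$\zeta_e=Q(|s_i|+|s_j|)+N_i+N_j,\qquad \hat A_e=D_e\!\!\prod_{\text{hops on }e}\!\!(1+Q|a-1|),\qquad B_e=(1+\hat A_e)e^{2\zeta_e}.$$

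Call a real function $f_e$ of the history *$\eta$-admissible* if it has three properties:

- It depends only on $n_i(0)$, $n_j(0)$ and the hops on $\bar e$.
- It is invariant under reversal.
- It satisfies $|f_e-1|\le\eta B_e$.

**Lemma 2.** For each $\lambda\ge0$ there is $C_\lambda$, independent of $Q$, such that the following holds for $\delta$ small depending on $Q$ and $\lambda$. The functions $w_e$, $w_eo_i$ and $w_eo_j$ are $(5/Q)$-admissible. For all $m$ and all bond sets $X$,

$$\mathbb E_m\prod_{e\in X}B_ee^{\lambda\zeta_e}\le C_\lambda^{|X|}. \tag{6}$$

*Proof.* Take $\delta R\le1/Q$ and $R+1\le1/\delta$. Then $|Y_e|$ and $|u_i(\tau)-m_i|+|u_j(\tau)-m_j|$ are both at most $\zeta_e/Q$.

If $\zeta_e<Q$, the two occupations stay in $I$, because $R+1\le\kappa\ell$. Hence $1-D_e\le\zeta_e/Q$ in all cases. Also $|A_e-1|D_e\le\hat A_e/Q$ and $|e^{Y_e}-1|\le e^{\zeta_e}/Q$. The identity

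$$w_e-1=(A_e-1)D_ee^{Y_e}+D_e(e^{Y_e}-1)+(D_e-1)$$

gives $|w_e-1|\le2(1+\hat A_e)e^{\zeta_e}/Q$. Finally, $|o_i-1|\le\delta(R+\zeta_e/Q)\le e^{\zeta_e}/Q$. Admissibility follows.

For (6), expand $\prod_{e\in X}(1+\hat A_e)$ over subsets $X'\subset X$. The exponentials contribute at most $e^{2d(\lambda+2)Q|s_i|}$ per site of $X$, and at most $\omega=e^{4d(\lambda+2)}$ per hop on $\bar X$.

Condition on $n(0)$ and treat the two half-intervals separately. For a jump process with nonnegative jump weights, the Feynman-Kac average over a time $\tau$ is at most

$$\exp\Big(\tau\sup_n\Big[\sum_{\rm jumps}\text{rate}\times(\text{weight}-1)-\text{potential}\Big]\Big).$$

By (3), the bracket is here at most

$$K\omega|\bar X|+\sum_{e\in X'}\big[C\omega Q\delta\,(1+u_i^2+u_j^2)-h_e(u-m)\big].$$

Now $u_i^2+u_j^2\le4R^2+2h_e(u-m)/c_0$ and $\delta R^2=\sqrt\delta$. For small $\delta$, the bracket is therefore at most $(4dK\omega+1)|X|$, uniformly in $n(0)$.

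Each site factor has mean at most 2 for small $\delta$, since $\kappa\to0$ and $R\to\infty$. Thus (6) holds with $C_\lambda=8e^{4dK_{\max}\omega+1}$. ∎

### D. Polymer expansion

We need an operator version of Dobrushin's induction for polymer gases [22].

**Lemma 3.** Attach a Hilbert space to each bond. For nonempty bond sets $S$, let $O_S$ be self-adjoint operators acting on the factors in $S$. Assume $\sum_{S\ni e}2^{|S|}\|O_S\|\le\vartheta\le1$ for every $e$. Let $\Xi(E)$ be the sum of $\prod O_S$ over families of disjoint subsets of $E$. Then $\Xi(E)>0$, and for $e\in E$,

$$(1-\vartheta/2)\,\Xi(E\setminus e)\le\Xi(E)\le(1+\vartheta/2)\,\Xi(E\setminus e).$$

*Proof.* We use induction on $|E|$, starting from $\Xi(\emptyset)=1$. We have

$$\Xi(E)-\Xi(E\setminus e)=\sum_{e\in S\subset E}O_S\,\Xi(E\setminus S).$$

The operator $\Xi(E\setminus S)$ commutes with $O_S$. By induction it lies between $0$ and $2^{|S|-1}\Xi(E\setminus e)$. The sum therefore lies between $\pm(\vartheta/2)\Xi(E\setminus e)$. ∎

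For a family $f=(f_e)$ and angles $\psi_e$ on the bonds, set

$$F_f(\psi)=\mathbb E_m\Big[e^{iJ\cdot\psi}\prod_ef_e\Big].$$

This average includes open histories. Integrating $e^{-ik\cdot\theta}F_f(\nabla\theta)$ over $\theta$ selects those with $q=k$. For a Fourier series $z(\psi)$ we use the submultiplicative norm $\|z\|_\lambda=\sum_l|\hat z(l)|e^{\lambda|l|_1}$.

**Lemma 4.** Given $\lambda\ge0$ and $\vartheta\in(0,1]$, there is $\eta>0$, independent of $Q$, with the following property for small $\delta$. If every $f_e$ is $\eta$-admissible, then

$$F_f(\psi)=e^{K\sum_e(\cos\psi_e-1)}\sum_{\{S\}\ \rm disjoint}\ \prod_Sz_S(\psi),\qquad\sum_{S\ni e}2^{|S|}\|z_S\|_\lambda\le\vartheta. \tag{7}$$

Each $z_S$ is real and depends only on the angles in $S$. Moreover $F_f>0$, and replacing one $f_e$ by another $\eta$-admissible function changes $F_f$ by a factor of at most $1+2\vartheta$.

*Proof.* Write $\prod_ef_e=\sum_X\prod_{e\in X}(f_e-1)$. Split $X$ into components, joining $e$ and $e'$ when $\bar e$ and $\bar e'$ overlap. Different components involve independent variables. Each bond outside $\bar X$ contributes $e^{K(\cos\psi_e-1)}$. This gives the expansion in (7), with

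$$z_S=e^{K\sum_{e\in S}(1-\cos\psi_e)}\sum_{X\ {\rm connected},\ \bar X=S}\mathbb E_m\Big[e^{i\sum_{e\in S}J_e\psi_e}\prod_{e\in X}(f_e-1)\Big].$$

Reversal makes $z_S$ real. We have $\sum_{e\in S}|J_e|\le\sum_{e\in X}\zeta_e$ and $|X|\ge|S|/(4d)$. For $\eta C_\lambda\le1$, Eq. (6) then gives

$$\|z_S\|_\lambda\le\big[2e^{K(1+e^\lambda)}(\eta C_\lambda)^{1/(4d)}\big]^{|S|}.$$

Only connected $S$ occur, and at most $C^n$ of size $n$ contain a given bond. So (7) holds for small $\eta$.

The last two claims follow from Lemma 3 with scalar $O_S$, because changing $f_e$ affects only the $z_S$ with $S\ni e$. ∎

## III. Finite-temperature phase diagram

Our main result compares the quantum model with the XY model on the same torus.

**Theorem 1.** Fix $d\ge2$, $v\in[0,1/(2d))$, $K_{\max}$ and $\varepsilon\in(0,1)$. There is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$, $K\le K_{\max}$, all even $L\ge4$ and all $x\ne y$.

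(a) Let the $\xi_e$ be independent exponential variables of mean $\varepsilon$. Then $|\langle n_x\rangle/\nu-1|\le\varepsilon$, and

$$|G(x,y)|\le(1+\varepsilon)\,\nu\,\mathbb E\,\Gamma_{K+\xi}(x,y),\qquad\rho_s\le T\,\mathbb E\,\Upsilon_{K+\xi}.$$

(b) If (S) holds and $K\ge\varepsilon$, then

$$G(x,y)\ge(1-\varepsilon)\,\nu\,\Gamma_{K-\varepsilon}(x,y),\qquad\rho_s\ge T\,\Upsilon_{K-\varepsilon}.$$

The phase diagram follows from this comparison.

**Theorem 2.** Fix $d$, $v$, $K_{\max}$ and $\varepsilon$ as above. There are $\delta_0,c,C>0$ such that the following holds for $\delta\le\delta_0$ and $K\le K_{\max}$.

(a) *Normal fluid.* If $d=2$ and $K\le K_c-\varepsilon$, then for all $L$,

$$|G(x,y)|\le C\nu e^{-c|x-y|},\qquad \rho_s\le CTe^{-cL}.$$

(b) *KT phase.* If $d=2$, $K\ge K_c+\varepsilon$ and (S) holds, then $M(\mathbf k_\sigma)\ge\nu L/5$. For $x\ne y$,

$$\frac{\nu}{9|x-y|}\le\liminf_{L\to\infty}G(x,y)\le\limsup_{L\to\infty}G(x,y)\le\frac{C\nu}{|x-y|^{c}} .$$

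(c) *Condensate.* If $d\ge3$, $K\ge K_d+\varepsilon$ and (S) holds, then $\liminf_LM(\mathbf k_\sigma)/L^d\ge c\nu$.

Consider the dipolar case $t'<0\le t$ on the square lattice, in the regime

$$|t'|\ll U\ll\nu^2|t'|,\qquad t=O(\nu|t'|),\qquad T\ \text{of order}\ \nu^2|t'|. \tag{8}$$

As noted in [2–4], the hopping changes sign at a particular density, here $n_*=t/(2|t'|)$. Condition (S) holds with the single cutoff $n_-=\lceil n_*\rceil$ when $n_*<\nu$, and with $n_+=\lfloor n_*\rfloor+1$ when $n_*>\nu$. At $t=0$ nothing is truncated.

Since $|\nu-n_*|=KT/(4\nu|t'|)$, the distance $\ell$ is of order $\nu$ whenever $K$ is bounded away from zero. The cutoff thus lies many thermal widths $\sqrt{T/U}$ from the mean filling. All three entries of (2) tend to zero in the regime (8), with or without it.

As $t$ grows at fixed $T<4\nu^2|t'|/K_c$, the system passes through three phases:

| Hopping | Phase | $\langle b_x^\dagger b_y\rangle$ |
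|---|---|---|
| $t<2\nu\lvert t'\rvert-(K_c+\varepsilon)T/(2\nu)$ | staggered superfluid | algebraic, alternating in sign |
| $\lvert t+2\nu t'\rvert<(K_c-\varepsilon)T/(2\nu)$ | normal fluid | exponentially decaying |
| $t>2\nu\lvert t'\rvert+(K_c+\varepsilon)T/(2\nu)$ | ordinary superfluid | algebraic, positive |

The change from algebraic to exponential decay is confined to $|K-K_c|<\varepsilon$, where $\varepsilon\to0$ as $\delta\to0$. This is the precise meaning of Eq. (1). The limiting boundaries are straight lines with slopes $\mp2\nu/K_c$, so the opposite slopes seen in [4] become equal in magnitude. At $t=0$, the staggered superfluid melts at $4\nu^2|t'|/K_c\simeq3.57\,\nu^2|t'|$.

For the standard Bose-Hubbard model, $t'=V=0$, condition (S) holds without truncation. Theorem 2 then applies for $t/\nu\ll U\ll\nu t$ and $T$ of order $\nu t$.

These results have three limits:

- The threshold $\delta_0$ is not computed, and the filling $\nu\approx2$ simulated in [4] is not covered.
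- For $tt'<0$, superfluidity is proved only with the cutoff above. The normal fluid needs none.
- We do not resolve the window $|K-K_c|<\varepsilon$ or derive the universal jump. In the superfluids, $\rho_s$ is bounded only in terms of the classical stiffness.

## IV. Lower bounds in the superfluid phases

We prove Theorem 1(b). Each $w_e$ is split into a simple part and a remainder, in the manner of Edwards and Sokal [23]. Away from the bonds that carry the remainder, the hops form an exact XY current model. The rest of the history acts on that model only through charges, and Lemma 1 holds for arbitrary charges.

### A. Splitting the weights

Call the $N$ hop times of a directed bond *regular* if every subinterval of length $\tau$ contains $N\tau$ of them, up to an error of at most $2Q$. Let $r(N)$ be the probability that $N$ independent uniform times are regular. Then $r(N)=1$ for $N\le Q$.

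For $N>Q$, divide the time interval into at most $2N/Q$ cells of lengths $l_a/N$, with integers $1\le l_a\le Q$. The times are regular if each cell contains exactly $l_a$ of them. Stirling's bounds give

$$r(N)\ge\frac{N!}{N^N}\prod_a\frac{l_a^{l_a}}{l_a!}\ge\prod_a\frac1{\mathrm e\sqrt{l_a}}\ge(\mathrm e\sqrt Q)^{-2N/Q}.$$

Put $\varrho=(1-1/Q)(\mathrm e\sqrt Q)^{-2/Q}$, so that $1-\varrho\le3/\sqrt Q$. Define

$$g_e=\mathbf 1\big[|s_i|+|s_j|\le Q^{-1/2}\big]\ \mathbf 1[\text{all directed bonds of }\bar e\text{ are regular}]\ \prod_\pm\frac{\varrho^{N_e^\pm}}{r(N_e^\pm)} .$$

Then $0\le g_e\le(1-1/Q)^{N_e^++N_e^-}$. If $\zeta_e<\sqrt Q$, then $g_e=\varrho^{N_e^++N_e^-}$. Hence $1-g_e\le3\zeta_e/\sqrt Q$ in all cases.

Fix $p\in(0,\frac14]$ and define $g_e'$ by

$$w_e=(1-p)\,g_e+p\,g_e' . \tag{9}$$

Both $g_e$ and $g'_e$ are admissible with $\eta=8/(p\sqrt Q)$. Choose $Q$ so large that Lemma 4 applies with $\lambda=0$ and $\vartheta=1$, and that $e^{-2/Q}\ge1-p$. We claim that for small $\delta$,

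$$g'_e\ge0\quad\text{whenever }|q_i|,|q_j|\le1 . \tag{10}$$

If $g_e=0$, this follows from (S), which gives $w_e\ge0$.

If $g_e>0$, regularity shows that $n_i(\tau)-n_i(0)$ differs from $\tau q_i$ by at most $8dQ$, however many hops occur. The same holds at $j$. For small $\delta$ it follows that

$$|u_i(\tau)-m_i|+|u_j(\tau)-m_j|\le2Q^{-1/2},\qquad|Y_e|\le1/Q .$$

Both occupations then stay in $I$, and $D_e\ge e^{-1/Q}$. Equation (3) and $K\ge\varepsilon$ give $a\ge1-1/Q$ for each hop on $e$. Therefore $w_e\ge e^{-2/Q}g_e\ge(1-p)g_e$, which proves (10). On the same event, $o_i,o_j\ge1-\delta(R+1)$.

### B. The remainders are sparse

Insert (9) into (4) and expand. Call $e$ *marked* if it carries $pg'_e$, and let $\Delta$ be the set of marked bonds. Let $f^\Delta$ equal $g'$ on $\Delta$ and $g$ elsewhere. The share of $\Delta$ in the partition function is

$$\mathbb P(\Delta)=\frac1{\mathcal Z(0)}\,p^{|\Delta|}(1-p)^{dL^d-|\Delta|}\sum_m\pi(m)\int d\theta\,F_{f^\Delta}(\nabla\theta).$$

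By Lemma 4 this is a probability law, and for $e\notin\Delta$,

$$\frac{\mathbb P(\Delta\cup e)}{\mathbb P(\Delta)}\le\frac{3p}{1-p}\le4p .$$

Revealing the bonds one at a time shows that $\Delta$ is stochastically dominated by independent bond percolation of density $4p$.

Write the percolation variable at $e$ as a product of $4d-1$ independent Bernoulli variables, one assigned to each bond of $\bar e$. A bond can belong to $\bar\Delta$ only if one of the variables assigned to it equals 1. So $\bar\Delta$ is dominated by independent percolation of density

$$p'=(4d-1)(4p)^{1/(4d-1)} .$$

### C. Reduction to the XY model

Call the bonds outside $\bar\Delta$ *free*. Freeze $m$, $\Delta$, $n(0)$ and the hops on $\bar\Delta$. Let $q^*$ be the contribution of the frozen hops to $q$.

The hops on a free bond $e$ enter no factor $g'$. They enter the neighboring factors $g$ only through a regularity indicator that $g_e$ already contains. Hence

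$$\prod_ef_e^\Delta=\Theta\prod_{e\ \rm free}\ \prod_\pm\mathbf 1[\text{regular}]\,\frac{\varrho^{N_e^\pm}}{r(N_e^\pm)},$$

where $\Theta$ depends only on the frozen data.

Averaging over the times cancels $r$. Each free directed bond is left with weight $e^{-K/2}(\varrho K/2)^N/N!$. This is exactly the current expansion of the XY model with coupling $\varrho K$ on the free bonds and zero on the others. Denote that model by a subscript $\Delta$.

The average over free hops with the constraint $q=k$ is therefore $\Theta\,Z_\Delta(q^*-k,0)$, times a positive constant independent of $k$. If $Z_\Delta(q^*,0)>0$, the frozen data extend to a history with $q=0$, so $\Theta\ge0$ by (10).

Now expand (5) in the same way. Every history contributes a nonnegative amount, again by (10), so we may discard terms. We keep only frozen data with $Z_\Delta(q^*,0)>0$.

We also keep only those $\Delta$ for which $x$ and $y$ each touch a free bond. For the other $\Delta$ we have $\Gamma_\Delta(x,y)=0$. In the retained terms, $o_xo_y\ge1-\varepsilon$ for small $\delta$. Lemma 1(i) gives

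$$\tfrac12\sum_\pm\Theta\,Z_\Delta(q^*\mp k_{xy},0)\ge\Theta\,Z_\Delta(q^*,0)\,\Gamma_\Delta(x,y).$$

Summing over the frozen data yields

$$G(x,y)\ge(1-\varepsilon)\,\nu\sum_\Delta\mathbb P(\Delta)\,\Gamma_\Delta(x,y).$$

With a twist, the frozen hops contribute only a phase. Applying Lemma 1(ii) to (4) gives

$$1-\mathcal Z(\alpha)/\mathcal Z(0)\ge\sum_\Delta\mathbb P(\Delta)\,\Psi_\Delta(\alpha).$$

By Sec. IV B and Lemma 1(iii), the two averages are at least $\Gamma_{K'}$ and $\Psi_{K'}$, where

$$1-e^{-2K'}=(1-p')(1-e^{-2\varrho K}).$$

Choose first $p$ small, then $Q$ large, and then $\delta$ small. This makes $K'\ge K-\varepsilon$ for all $K\le K_{\max}$. Monotonicity gives the bound on $G$. Dividing the twist inequality by $\alpha^2/2$ and letting $\alpha\to0$ gives the bound on $\rho_s$. ∎

## V. Upper bounds in the presence of the sign problem

We prove Theorem 1(a) for $K>0$. The case $K=0$ follows by continuity in $t$ at fixed $L$. The weights $w_e$ may now be negative, so we run Ginibre's duplication argument with a positive operator in place of positive weights.

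Let $b=\varepsilon/(1+\varepsilon)$ and $\cosh\lambda=1/b$. Define

$$P(\psi)=\frac1{1-b\cos\psi}=c_b\sum_{l\in\mathbb Z}e^{-\lambda|l|}e^{il\psi},\qquad W(\psi)=\prod_ee^{K\cos\psi_e}P(\psi_e),$$

where $c_b>0$. Choose $\vartheta$ with $(1+2\vartheta)^2\le1+\varepsilon$. Take $\eta$ from Lemma 4 and $Q\ge5/\eta$.

**Lemma 5.** For every $\eta$-admissible family $f$, the kernel $W(\psi-\psi')F_f(\psi+\psi')$ is positive semidefinite.

*Proof.* For one bond, let $\chi(\psi)\in\ell^2(\mathbb Z)$ have components $\sqrt{c_b}\,e^{-\lambda|l|/2}e^{il\psi}$. Then $\langle\chi(\psi'),\chi(\psi)\rangle=P(\psi-\psi')$.

The weighted shift $(\mathcal Ty)_l=e^{\lambda(|l+1|-|l|)/2}y_{l+1}$ satisfies $\mathcal T\chi(\psi)=e^{i\psi}\chi(\psi)$ and $\|\mathcal T^{\pm1}\|\le e^{\lambda/2}$. Taking tensor products over bonds, set

$$O_S=\sum_{l\in\mathbb Z^S}\hat z_S(l)\,(\mathcal T^{-l})^\dagger\,\mathcal T^{l}.$$

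This operator is self-adjoint because $z_S$ is real, and $\|O_S\|\le\|z_S\|_\lambda$. Its matrix element between $\chi(\psi')$ and $\chi(\psi)$ on the bonds of $S$ is $z_S(\psi+\psi')\prod_{e\in S}P(\psi_e-\psi'_e)$. By (7),

$$W(\psi-\psi')F_f(\psi+\psi')=e^{K\sum_e(2\cos\psi_e\cos\psi'_e-1)}\,\langle\chi(\psi'),\Xi\,\chi(\psi)\rangle ,$$

where $\Xi$ is the operator of Lemma 3 for the set of all bonds. That lemma gives $\Xi>0$. Both factors are thus positive semidefinite kernels, and so is their product. ∎

Put $\psi=\nabla\phi$ and $\psi'=\nabla\phi'$. Test the kernel with $\sin(\phi_x-\phi_y)$ and with $\cos(\phi_x-\phi_y)$. In the variables $\theta=\phi+\phi'$ and $\theta'=\phi-\phi'$, this gives

$$\iint d\theta\,d\theta'\,\big[\cos(\theta'_x-\theta'_y)\mp\cos(\theta_x-\theta_y)\big]\,W(\nabla\theta')F_f(\nabla\theta)\ge0 .$$

Let $f$ be the family $w$ with $o_x$ and $o_y$ attached to two distinct bonds. Lemma 4 gives $F_f\le(1+\varepsilon)F_w$. Summing over $m$ in (5), we obtain

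$$|G(x,y)|\le(1+\varepsilon)\,\nu\,\langle\cos(\theta_x-\theta_y)\rangle_W , \tag{11}$$

where the average uses the weight $W(\nabla\theta)$. Attaching $o_x$ to two bonds at $x$ gives the density estimate by Lemma 4, since $o_x^2=n_x/\nu$ on closed histories.

Next, test the kernel for $f=w$ with the difference of the laws of $\nabla\phi+\alpha/2$ and $\nabla\phi-\alpha/2$. Write $Z_W(\alpha)=\int d\theta\,W(\nabla\theta+\alpha)$. Both partition functions are even in $\alpha$, so

$$Z_W(0)\,\mathcal Z(\alpha)\ge Z_W(\alpha)\,\mathcal Z(0). \tag{12}$$

Finally, $P(\psi)=b^{-1}\int_0^\infty e^{-\xi/b}e^{\xi\cos\psi}d\xi$. The model $W$ is therefore a mixture of XY models with couplings $K+\xi_e$. The mixing density is proportional to $Z_{K+\xi}(0,0)\prod_ee^{-\xi_e/b}$.

Because $\partial\ln Z/\partial\xi_e\le1$, each $\xi_e$, given the others, is dominated by an exponential variable of rate $1/b-1=1/\varepsilon$. The whole field is thus dominated by independent exponentials of mean $\varepsilon$.

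By monotonicity, (11) gives the stated bound on $G$. Likewise, (12) gives

$$1-\mathcal Z(\alpha)/\mathcal Z(0)\le\mathbb E\,\Psi_{K+\xi}(\alpha)\le\tfrac12\alpha^2\,\mathbb E\,\Upsilon_{K+\xi}.$$

Letting $\alpha\to0$ completes the proof of Theorem 1. ∎

## VI. Decay of correlations and finite-size behavior

We deduce Theorem 2 from Theorem 1, applied with a smaller tolerance $\varepsilon'\le\min(\varepsilon/2,1/9)$.

*Normal fluid.* Decreasing $\varepsilon$ if necessary, assume $K_1=K_c-\varepsilon>0$. By monotonicity it suffices to bound $\bar\Gamma=\mathbb E\,\Gamma_{K_1+\xi}$ and $\mathbb E\,\Upsilon_{K_1+\xi}$. By (F1), some box $\Lambda$ of radius $r_0$ centered at $x$ satisfies

$$\sum_{x'\in\partial\Lambda}\Gamma^\Lambda_{K_1}(x,x')\le\tfrac14 .$$

Put $\Omega=\exp[(1+1/K_1)\sum_{e\subset\Lambda}\xi_e]$, and take $\varepsilon'$ so small that $\mathbb E\,\Omega^2\le2$. Let $\xi^\circ$ be $\xi$ with its entries in $\Lambda$ set to zero. For $|x-y|>2r_0$, (F2) and Lemma 1(iv) give

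$$\Gamma_{K_1+\xi}(x,y)\le\Omega^2\sum_{x'\in\partial\Lambda}\Gamma^\Lambda_{K_1}(x,x')\,\Gamma_{K_1+\xi^\circ}(x',y).$$

Since $\Omega$ and $\xi^\circ$ are independent and $\xi^\circ\le\xi$, we get $\bar\Gamma(x,y)\le\frac12\max_{x'\in\partial\Lambda}\bar\Gamma(x',y)$. Iteration gives exponential decay, uniformly in $L$.

For the stiffness, take two cuts $\mathcal C$ and $\mathcal C'$ perpendicular to the first axis and $L/2$ apart. The partition function depends only on the sum of the twists placed on them. Differentiating once with respect to each gives

$$\Upsilon=-\sum_{e\in\mathcal C,\ e'\in\mathcal C'}K_eK_{e'}\,\langle\sin\nabla_e\theta\,\sin\nabla_{e'}\theta\rangle .$$

Lemma 1(iv), the Cauchy-Schwarz inequality and $\Gamma^2\le\Gamma$ then give

$$\mathbb E\,\Upsilon_{K_1+\xi}\le CL^2\max_{|x-y|\ge L/2-1}\bar\Gamma(x,y)^{1/2}.$$

This proves Theorem 2(a).

*KT phase.* Theorem 1(b) gives $G\ge\frac89\nu\,\Gamma_{K_c}$. Correlations on the torus dominate those in any embedded free box, so (F1) gives the pointwise lower bound. Summing the boundary estimate of (F1) over concentric boxes, as in [8], gives

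$$M(\mathbf k_\sigma)=\sum_yG(0,y)\ge\tfrac89\,\nu\,(L/2-1)\ge\nu L/5 .$$

For the upper bound, let $r=|x-y|$ and use (F3) with

$$\gamma_i=c'\ln\frac{1+r}{1+\min(|i-x|,r)} .$$

Then $|\nabla_e\gamma|\le c'$ and $\sum_e(\nabla_e\gamma)^2\le Cc'^2\ln(1+r)$. Averaging over $\xi$ gives $\mathbb E\,\Gamma_{K+\xi}\le(1+r)^{-c'+Cc'^2}$ for small $c'$. The exponent is negative once $c'<1/C$, so Theorem 1(a) completes the proof of (b).

*Condensate.* Sum Theorem 1(b) over $y$ and apply (F4) at coupling $K-\varepsilon'\ge K_d+\varepsilon/2$. This proves (c). ∎

## VII. Conclusion

At large filling, we have established the sequence of staggered superfluid, normal fluid and ordinary superfluid in the thermodynamic limit. Equation (1) gives both boundaries with their exact asymptotic prefactor. The proof needs no reflection positivity of the quantum model. It also yields a KT phase in two dimensions and a condensate in three for the untruncated Bose-Hubbard model.

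It remains open to remove the cutoff from the lower bound when $tt'<0$, to reach fillings of order one, and to treat the staggered supersolid at $V>U/4$.
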